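\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Cant}{2^{\omega}}
\newcommand{\Cube}{I^{\omega}}
\newcommand{\Rat}{\mathbb{Q}}
\DeclareMathOperator{\cd}{codim}

\title{Closed Sets of Measures, Neutrality, and Infinite Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a basis theorem for effectively closed sets of product measures that have finite homological codimension. It yields a non-total continuous degree that contains no neutral measure, which answers a question of Day and Miller. We also characterize the degrees that do contain neutral measures. By relativizing the basis theorem, we construct a compact metrizable space that is not countable-dimensional, although all its subspaces have property~C and hence are weakly infinite-dimensional.
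\end{abstract}

\section{Introduction}

The space of probability measures on $\Cant$ is infinite-dimensional, and computability theory can detect this. Levin \cite{Lev} used a fixed point argument to construct a \emph{neutral measure}, for which every real is random. Miller \cite{Mil} used another to construct points of the Hilbert cube that have no representation of least Turing degree. Such points are said to have \emph{non-total} continuous degree.

Day and Miller \cite{DM} connected the two constructions. Every neutral measure has non-total degree. Moreover, the Turing ideals below neutral measures are exactly the countable Scott ideals, just as for non-total degrees. They asked whether every non-total continuous degree contains a neutral measure.

There is a parallel question in dimension theory. Pol \cite{Pol81} solved Alexandroff's problem by constructing a weakly infinite-dimensional compactum that is not countable-dimensional. His space contains a strongly infinite-dimensional subspace. Is this unavoidable? In other words, is a compactum countable-dimensional if \emph{all} its subspaces are weakly infinite-dimensional? To our knowledge this has remained open; see \cite{Eng,Pol90} for background. The closest work on the effective side is by Kihara and Pauly \cite{KP}. They showed that countable dimension corresponds to totality relative to an oracle, and used this to distinguish many compacta of Pol's type.

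\medskip
This article answers both questions in the negative. We also show that neutral measures, weakly neutral measures and Miller's fixed points occupy exactly the same degrees.

One ingredient comes from Reimann's effective proof of Frostman's Lemma \cite{Rei}. He collects the measures that dominate a semimeasure, subject to a Frostman bound, into a $\Pi^0_1$ class. He then selects one by a basis theorem, and relativizes to obtain a classical result. We use the first step, and the other two have analogues here. Classes of dominating measures give the characterization of the neutral degrees. A new basis theorem, which preserves finite codimension where Reimann's preserves randomness, gives a non-total degree of a different kind. Relativization gives the compactum. The effectivity of the basis theorem is what makes this last step work: the selection takes only one jump, so the selected points form a $G_\delta$ set.

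Homological codimension in the Hilbert cube goes back to Daverman and Walsh \cite{DW}. Banakh and Cauty \cite{BC} used nested, homologically nontrivial closed sets to escape countable unions of hereditarily disconnected sets. Our construction combines this device with the pattern of the low basis theorem \cite{JS}. The main new ingredient is Lemma~\ref{lem-diag}.

Section~\ref{sec-prelim} reviews degrees, randomness and codimension. Section~\ref{sec-basis} proves the basis theorem. Section~\ref{sec-cons} applies it to neutral measures and to dimension theory, and Section~\ref{sec-concl} lists open questions. We assume basic computability theory and singular homology.

\section{Measures, Degrees, and Codimension}\label{sec-prelim}

\subsection{Continuous degrees}

Let $\Cube=[0,1]^\omega$, with the metric $\sum_n2^{-n}|\alpha_n-\beta_n|$. We think of $\alpha\in\Cube$ as the product measure on $\Cant$ under which the $n$th bit is $1$ with probability $\alpha_n$. A \emph{box} is a product of relatively open intervals with rational endpoints, almost all equal to $[0,1]$. Let $N(\alpha)$ be the set of codes of boxes containing $\alpha$.

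Let $(\Gamma_e)$ be the standard list of enumeration operators, and put $W_e^\alpha=\Gamma_e(N(\alpha))$. Sets of this form are \emph{r.e.\ in $\alpha$}. We write $\beta\le\alpha$ if $N(\beta)$ is r.e.\ in $\alpha$. The equivalence classes of $\le$ are the \emph{continuous degrees} \cite{Mil}.

Every countable array of numbers in $[0,1]$ is treated as a point of $\Cube$. This covers reals $z\in\Cant$, joins $\alpha\oplus z$, and probability measures $\mu$, given by the values $\mu(\sigma)$ on the cylinders $[\sigma]$. A product measure has the same degree as its sequence of parameters. On $\Cant$, the relation $\le$ is Turing reducibility. A degree is \emph{total} if it contains an element of $\Cant$.

For $z\in\Cant$, the sets $\{\alpha: j\in W_e^{\alpha\oplus z}\}$ are uniformly $\Sigma^0_1(z)$. Every $\Sigma^0_1(z)$ subset of $\Cube$ has the form $\{u>0\}$ for a $z$-computable $u:\Cube\to[0,1]$, uniformly: add up rapidly decreasing multiples of bump functions for the enumerated boxes. In particular, if $A$ is r.e.\ in $\alpha$, then $A=\{j:u_j>0\}$ for some $u\le\alpha$.

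\begin{defn}
A point $\alpha$ has the \emph{separation property} if for all disjoint sets $A,B$ r.e.\ in $\alpha$ there is $s\le\alpha$ in $\Cube$ with $s_j=0$ for $j\in A$ and $s_j=1$ for $j\in B$.
\end{defn}

This property depends only on the degree of $\alpha$.

Say that $e$ \emph{names} $y\in[0,1]$ from $\alpha$ if $W_e^\alpha$ is the set of codes of rational open intervals containing $y$. We call $\alpha$ a \emph{diagonal fixed point} if $\alpha_e=y$ whenever $e$ names $y$ from $\alpha$. This is our form of Miller's diagonally not computably diagonalizable sequences.

\subsection{Randomness and neutral measures}

As in \cite{Rei}, a real is \emph{$\mu$-random} if, for some representation of $\mu$, it passes all Martin-L\"of tests for $\mu$ that are r.e.\ in that representation. A \emph{uniform test} is a lower semicomputable function $t(\mu,x)\in[0,\infty]$ with $\int t(\mu,x)\,d\mu(x)\le1$ for every probability measure $\mu$. Day and Miller \cite{DM} proved that $x$ is $\mu$-random if and only if $t(\mu,x)<\infty$ for every uniform test $t$.

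\begin{defn}
A measure $\mu$ is \emph{weakly neutral} if every real is $\mu$-random. It is \emph{neutral} if $t(\mu,\cdot)$ is bounded for every uniform test $t$; equivalently, if $t(\mu,\cdot)\le1$ for some universal uniform test $t$.
\end{defn}

A \emph{semimeasure} is a function $\eta:2^{<\omega}\to[0,1]$ with $\eta(\sigma)\ge\eta(\sigma0)+\eta(\sigma1)$. It is \emph{enumerable in $\alpha$} if $\{(\sigma,q):q\in\Rat,\ q<\eta(\sigma)\}$ is r.e.\ in $\alpha$. Every semimeasure $\eta$ is dominated by a probability measure: start with mass $1$, and put $\mu(\sigma0)=\eta(\sigma0)$ and $\mu(\sigma1)=\mu(\sigma)-\eta(\sigma0)$.

\subsection{Codimension}

All homology is singular, with coefficients in $\mathbb Z/2$. Given a locally closed $R\subseteq\Cube$, choose an open set $W$ in which $R$ is closed, and put
\[
 h_j(R)=H_j(W,W\setminus R).
\]
By excision, the choice of $W$ does not matter. If $R'$ is open in $R$, inclusion induces a map $h_j(R')\to h_j(R)$. The sequence of a triple, the Mayer--Vietoris sequence and the compactness of chains give the following.

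\begin{enumerate}[(H1)]
\item If $S$ is closed in $R$, there is an exact sequence
\[
 \cdots\to h_{j+1}(S)\xrightarrow{\ \partial\ }h_j(R\setminus S)\to h_j(R)\to h_j(S)\to\cdots .
\]
It is natural with respect to inclusions of open subsets of $R$.
\item If $R_0,R_1$ are open in $R$, then
\[
 h_j(R_0)\oplus h_j(R_1)\to h_j(R_0\cup R_1)\to h_{j-1}(R_0\cap R_1)
\]
is exact. If $R_0,R_1$ are disjoint, the first map is an isomorphism.
\item If $R$ is a directed union of open subsets $R_i$, then $h_j(R)$ is the direct limit of the $h_j(R_i)$.
\end{enumerate}

\begin{defn}
The \emph{codimension} $\cd R$ is the least $j$ such that $h_j(R')\ne0$ for some $R'$ open in $R$. If there is no such $j$, then $\cd R=\infty$.
\end{defn}

Thus $\cd\Cube=0$, and every set of finite codimension is nonempty. We write
\[
 F_n^0=\{\alpha_n=0\},\qquad F_n^1=\{\alpha_n=1\},\qquad E_n=\{\alpha_n=1/2\}.
\]

\begin{lem}\label{lem-basic}
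Let $S\subseteq R$ be locally closed sets.
\begin{enumerate}[(a)]
\item $\cd S\ge\cd R$.
\item If $S$ is closed in $R$ and $\cd S=\infty$, then $h_j(R\setminus S)\to h_j(R)$ is an isomorphism for all $j$.
\item If $j\le\cd R$ and $(R_i)$ is an open cover of $R$, then the images of the $h_j(R_i)$ generate $h_j(R)$.
\item If $\cd R<\infty$, then every open cover of $R$ has a member of finite codimension.
\item If $n_1,\dots,n_m$ are distinct, then $\cd(E_{n_1}\cap\dots\cap E_{n_m})\ge m$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) An open subset $S'$ of $S$ is closed in some open subset $R'$ of $R$. For $j<\cd R$, both ends of the exact sequence $h_j(R')\to h_j(S')\to h_{j-1}(R'\setminus S')$ vanish.

(b) This is immediate from (H1).

(c) The group $h_{j-1}$ vanishes on all open subsets of $R$. So (H2) and induction give the claim for finite unions of the $R_i$, and (H3) gives it for $R$.

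(d) Let $j=\cd R$, and apply (c) to an open $R'\subseteq R$ with $h_j(R')\neq0$.

(e) Call the intersection $E$, and suppose $j=\cd E$ is finite. By (c), there is a box $B$ with $H_j(B,B\setminus E)\ne0$. This pair is homotopy equivalent to $(\mathbb R^m,\mathbb R^m\setminus\{0\})$, so $j=m$.
\end{proof}

A homology class does not depend on coordinates that are far enough out.

\begin{lem}\label{lem-late}
Let $R$ be locally closed and $c\in h_k(R)$. For all large $n$ the following holds. If $G$ is open and contains $F_n^0$ or $F_n^1$, then $c$ is in the image of $h_k(R\cap G)$.
\end{lem}

\begin{proof}
Represent $c$ by a chain in $W$ whose boundary lies in the open set $W\setminus R$. Sliding the $n$th coordinate to $0$ or to $1$ moves each point by at most $2^{-n}$. By compactness, for large $n$ this homotopy keeps the chain in $W$ and its boundary in $W\setminus R$. The resulting chain represents $c$ and lies in $G$.
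\end{proof}

\section{Effectively closed sets of measures and a basis theorem}\label{sec-basis}

\subsection{Cutting a closed set}

We need two ways to shrink a closed set while keeping its codimension finite. The first will ensure non-totality. A \emph{partition} between two sets is a closed set whose complement is the disjoint union of two open sets, one containing each of them.

\begin{lem}\label{lem-part}
Let $K\subseteq\Cube$ be closed with $\cd K<\infty$. For all large $n$, every partition $L$ between $F_n^0$ and $F_n^1$ satisfies $\cd(K\cap L)<\infty$.
\end{lem}

\begin{proof}
Take $R$ open in $K$ and a nonzero $c\in h_k(R)$, and let $n$ be as in Lemma~\ref{lem-late}. Write $\Cube\setminus L=G_0\sqcup G_1$, with $G_i$ open and $F_n^i\subseteq G_i$. If $\cd(K\cap L)=\infty$, then Lemma~\ref{lem-basic}(b) and (H2) give
\[
 h_k(R)=h_k(R\cap G_0)\oplus h_k(R\cap G_1).
\]
The class $c$ lies in both summands, so $c=0$, a contradiction.
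\end{proof}

The second way will exclude neutrality. For the rest of the article, put
\[
 U_i=\bigcup_{j}\Bigl(\tfrac12+2^{-\langle i,j\rangle-2},\ \tfrac12+2^{-\langle i,j\rangle-1}\Bigr)\qquad(i\in\omega).
\]
These sets are pairwise disjoint and uniformly $\Sigma^0_1$, and each accumulates at $1/2$ from the right.

Think of an open set $O_{n,i}$ as the place where an algorithm asserts that $\alpha_n\notin U_i$. The next lemma says that, on a set of finite codimension, the algorithm either asserts nothing about some coordinate or makes a false assertion.

\begin{lem}\label{lem-diag}
Let $K\subseteq\Cube$ be closed with $\cd K<\infty$, and let $O_{n,i}$ $(n,i\in\omega)$ be open. Then at least one of the sets
\begin{equation}\label{eq-sets}
 K\setminus\bigcup_iO_{n,i}\quad(n\in\omega),\qquad\quad K\cap O_{n,i}\cap\{\alpha_n\in U_i\}\quad(n,i\in\omega)
\end{equation}
has finite codimension.
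\end{lem}

\begin{proof}
Suppose they all have infinite codimension, and let $k=\cd K$. We claim that
\begin{equation}\label{eq-claim}
 \cd(K\cap E_n)=k\quad\text{for all large }n.
\end{equation}
This suffices. By Lemma~\ref{lem-basic}(a), our supposition passes to closed subsets of $K$, so we can apply \eqref{eq-claim} repeatedly. After $k+1$ steps we have a set of codimension $k$ inside $k+1$ distinct sets $E_n$. This contradicts Lemma~\ref{lem-basic}(a,e).

To prove \eqref{eq-claim}, fix $R$ open in $K$ and a nonzero $c\in h_k(R)$. Let $n$ be as in Lemma~\ref{lem-late}, and assume for a contradiction that $\cd(K\cap E_n)\ge k+1$. For $S$ open in $K$, write $S^{>q}=S\cap\{\alpha_n>q\}$, and define $S^{<q}$ likewise. By (H1) and (H2) there is an exact sequence, natural in $S$,
\begin{equation}\label{eq-seq}
 h_{k+1}(S\cap E_n)\xrightarrow{(\partial^+,\,\partial^-)}h_k(S^{>1/2})\oplus h_k(S^{<1/2})\longrightarrow h_k(S).
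\end{equation}

\emph{Step 1: $\partial^+\ne0$ for $S=R$.}
By Lemma~\ref{lem-late}, $c$ is the image of some $c^+\in h_k(R^{>1/2})$ and of some $c^-\in h_k(R^{<1/2})$. The pair $(c^+,c^-)$ maps to $c+c=0$. By exactness, $c^+$ is in the range of $\partial^+$, and $c^+\neq0$ because $c\neq0$.

\emph{Step 2: $\partial^+=0$ for $S=R\cap O_{n,i}$.}
Let $\gamma\in h_{k+1}(S\cap E_n)$. By (H3), $\partial^+\gamma$ is the image of some $a\in h_k(S^{>q})$, where $q>1/2$. Decreasing $q$, we may assume $q\in U_i$. Then $S\cap\{\alpha_n=q\}$ lies in a set of the second kind in \eqref{eq-sets}, so it has infinite codimension. Therefore
\[
 h_k(S)=h_k(S^{>q})\oplus h_k(S^{<q}).
\]
Under this decomposition, the image of $(\partial^+\gamma,\partial^-\gamma)$ in $h_k(S)$ has first component $a$, because $S^{<1/2}\subseteq S^{<q}$. This image is zero by \eqref{eq-seq}. Hence $a=0$, and so $\partial^+\gamma=0$.

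\emph{Step 3: the two steps conflict.}
Let $O=\bigcup_iO_{n,i}$. The set $(R\cap E_n)\setminus O$ has infinite codimension, so
\[
 h_{k+1}(R\cap E_n)=h_{k+1}(R\cap O\cap E_n).
\]
Since $\cd(K\cap E_n)\ge k+1$, Lemma~\ref{lem-basic}(c) shows that this group is generated by the images of the groups $h_{k+1}(R\cap O_{n,i}\cap E_n)$. By Step 2 and naturality, $\partial^+=0$ for $S=R$. This contradicts Step 1.

Thus $\cd(K\cap E_n)\le k$. The reverse inequality is Lemma~\ref{lem-basic}(a).
\end{proof}

\subsection{The basis theorem}

Next we check that one jump is enough to find sets of finite codimension.

\begin{lem}\label{lem-sigma2}
For $\Pi^0_1(z)$ classes $K\subseteq\Cube$, the property $\cd K<\infty$ is $\Sigma^0_2(z)$, uniformly in $z$ and an index of $K$.
\end{lem}

\begin{proof}
Let $W,V,V'$ range over finite unions of boxes. Finitely many such sets are cylinders over unions of cells of one rational grid in a finite-dimensional cube. So the homology of pairs of them, and the maps induced by inclusions, can be computed simplicially.

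Since chains are compact, $\cd K<\infty$ if and only if there are $k$, sets $V\subseteq W$ and a class $c\in H_k(W,V)$ such that
\begin{enumerate}[(i)]
\item $\overline V\cap K=\emptyset$, and
\item the image of $c$ in $H_k(W,W\setminus K)$ is nonzero.
\end{enumerate}
Condition (i) is $\Sigma^0_1(z)$ by compactness. Given (i), condition (ii) fails if and only if $c$ vanishes in $H_k(W,V')$ for some $V'$ with $V\subseteq V'\subseteq W$ and $\overline{V'}\cap K=\emptyset$. So (ii) is $\Pi^0_1(z)$.
\end{proof}

A \emph{rounding} of $\alpha$ is a real $b\in\Cant$ with $|\alpha_n-b_n|<2/3$ for all $n$. Every real that computes $\alpha$ computes a rounding of $\alpha$. Hence, if $\alpha\oplus z$ has total degree, then $b\le\alpha\oplus z$ for some rounding $b$ of $\alpha$.

The \emph{columns} of a set $A\subseteq\omega\times\omega$ are the sets $\{i:(n,i)\in A\}$.

\begin{thm}[Codimension Basis Theorem]\label{thm-basis}
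Let $z\in\Cant$, and let $K_0\subseteq\Cube$ be a $\Pi^0_1(z)$ class of finite codimension. Then $z'$ uniformly computes indices of nonempty $\Pi^0_1(z)$ classes $K_0\supseteq K_1\supseteq\cdots$ such that every $\alpha\in\bigcap_jK_j$ has the following properties.
\begin{enumerate}[(A)]
\item No rounding $b$ of $\alpha$ satisfies $b\le\alpha\oplus z$. In particular, $\alpha\oplus z$ has non-total degree.
\item If $A\subseteq\omega\times\omega$ is r.e.\ in $\alpha\oplus z$ and has no empty column, then $\alpha_n\in U_i$ for some $(n,i)\in A$.
\end{enumerate}
\end{thm}

\begin{proof}
We keep $\cd K_j<\infty$ throughout. Stages $2e$ and $2e+1$ deal with the uniformly $\Sigma^0_1(z)$ sets
\[
 O_{n,i}=\{\alpha:(n,i)\in W_e^{\alpha\oplus z}\}.
\]

\emph{Stage $2e$.} Take uniformly $z$-computable functions $u_n,v_n:\Cube\to[0,1]$ with
\begin{align*}
 \{u_n>0\}&=\{\alpha_n<1/3\}\cup\bigl(O_{n,0}\cap\{\alpha_n<2/3\}\bigr),\\
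 \{v_n>0\}&=\{\alpha_n>2/3\}\cup\bigl(O_{n,1}\cap\{\alpha_n>1/3\}\bigr).
\end{align*}
Then $L_n=\{u_n=v_n\}$ is a $\Pi^0_1(z)$ partition between $F_n^0$ and $F_n^1$. By Lemma~\ref{lem-part}, $\cd(K_{2e}\cap L_n)<\infty$ for some $n$. By Lemma~\ref{lem-sigma2}, $z'$ can find such an $n$ by searching for a witness. Put $K_{2e+1}=K_{2e}\cap L_n$.

If $W_e^{\alpha\oplus z}$ is the graph of a rounding of $\alpha$, then exactly one of $u_n(\alpha)$ and $v_n(\alpha)$ is positive, so $\alpha\notin K_{2e+1}$. The even stages therefore ensure (A).

\emph{Stage $2e+1$.} Consider the $\Pi^0_1(z)$ classes $D$ of the following two kinds:
\begin{enumerate}[(i)]
\item $D=\Cube\setminus\bigcup_iO_{n,i}$ for some $n$;
\item $D$ is the closure of a box, and $D\subseteq O_{n,i}\cap\{\alpha_n\in U_i\}$ for some $n,i$.
\end{enumerate}
By compactness, $z$ can enumerate indices for these classes. By Lemma~\ref{lem-diag} and Lemma~\ref{lem-basic}(a,d), one of them satisfies $\cd(K_{2e+1}\cap D)<\infty$. Again $z'$ can find one. Put $K_{2e+2}=K_{2e+1}\cap D$.

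Let $\alpha\in D$. In case (i), $W_e^{\alpha\oplus z}$ has an empty column. In case (ii), it contains a pair $(n,i)$ with $\alpha_n\in U_i$. The odd stages therefore ensure (B).
\end{proof}

Let $K^z$ denote the intersection obtained by starting from $K_0=\Cube$. By compactness it is a nonempty $\Pi^0_1(z')$ class.

\section{Consequences of the basis theorem}\label{sec-cons}

\subsection{The degrees of neutral measures}

To apply Theorem~\ref{thm-basis}, we need to know what a neutral measure can compute. A point with the separation property need not compute a member of each nonempty class that is $\Pi^0_1$ in it. It can, however, place a measure on the class.

\begin{lem}\label{lem-select}
Suppose $\alpha$ has the separation property. Let $P_e\subseteq\Cant$ be closed sets such that $\{(e,\sigma):[\sigma]\cap P_e=\emptyset\}$ is r.e.\ in $\alpha$. Then there is a sequence of probability measures $(\nu_e)\le\alpha$ with $\nu_e(P_e)=1$ whenever $P_e\ne\emptyset$.
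\end{lem}

\begin{proof}
Choose $u\le\alpha$ such that $u(e,\sigma)>0$ if and only if $[\sigma]\cap P_e=\emptyset$. By separation, there is $s\le\alpha$ with
\[
 s(e,\sigma)=\begin{cases}0&\text{if }u(e,\sigma1)>u(e,\sigma0),\\ 1&\text{if }u(e,\sigma0)>u(e,\sigma1).\end{cases}
\]
Define $\nu_e$ by $\nu_e(\sigma1)=s(e,\sigma)\nu_e(\sigma)$. If exactly one of $[\sigma0]$ and $[\sigma1]$ meets $P_e$, that one receives all the mass of $[\sigma]$. So if $P_e\neq\emptyset$, induction shows that every cylinder of positive measure meets $P_e$.
\end{proof}

\begin{thm}\label{thm-char}
The following are equivalent for $\alpha\in\Cube$.
\begin{enumerate}[(1)]
\item The degree of $\alpha$ contains a neutral measure.
\item The degree of $\alpha$ contains a weakly neutral measure.
\item $\alpha$ has the separation property.
\item The degree of $\alpha$ contains a diagonal fixed point.
\end{enumerate}
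\end{thm}

\begin{proof}
(1)$\Rightarrow$(2) follows from the description of randomness by uniform tests.

(2)$\Rightarrow$(3). We use the majority vote argument of \cite{JS}. Let $\mu$ be weakly neutral, and let $A,B$ be disjoint and r.e.\ in $\mu$. The class
\[
 P=\{x\in\Cant:x(j)=0\text{ for }j\in A,\ x(j)=1\text{ for }j\in B\}
\]
is nonempty, and it is $\Pi^0_1$ in every representation of $\mu$. If it were $\mu$-null, every representation would enumerate a test covering it. Hence $\mu(P)>0$, and there is $\sigma$ with $\mu(P\cap[\sigma])>\frac23\mu(\sigma)$. The numbers
\[
 m_j=\mu\{x\in[\sigma]:x(j)=1\}/\mu(\sigma)
\]
are below $1/3$ for $j\in A$ and above $2/3$ for $j\in B$. Truncating $3m_j-1$ to $[0,1]$ gives the required $s\le\mu$.

(3)$\Rightarrow$(1). Fix a computable map $\pi$ from $\Cant$ onto the probability measures. For example, read $x$ as a list of binary expansions of conditional probabilities. Following \cite{Rei}, form the classes of codes of dominating measures,
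\[
 P_e=\{x:\pi(x)(\sigma)\ge q\text{ for all }(\sigma,q)\in W_e^\alpha\}.
\]
By compactness, Lemma~\ref{lem-select} applies to these classes. With the resulting $\nu_e$, put
\[
 \mu^*(\sigma)=\sum_e2^{-e-1}\int\pi(x)(\sigma)\,d\nu_e(x).
\]
This defines a probability measure $\mu^*\le\alpha$. If $W_e^\alpha$ enumerates a semimeasure $\eta$, then $P_e\ne\emptyset$, and so $\mu^*(\sigma)\ge2^{-e-1}\eta(\sigma)$ for all $\sigma$.

Next we code $\alpha$. Let $\mu^{**}$ be the image of $\mu^*$ under the map that flips the bit following the first $1$. Let $\rho$ be the probability measure that is uniform on each cylinder $[0^n1i]$, with
\[
 \rho(0^n10)=2^{-n-2}(1-\alpha_n),\qquad \rho(0^n11)=2^{-n-2}(1+\alpha_n).
\]
Put $\mu=(\mu^*+\mu^{**}+\rho)/3$. Then $\mu\le\alpha$. Also $\alpha\le\mu$, since
\[
 \alpha_n=3\cdot2^{n+1}\bigl(\mu(0^n11)-\mu(0^n10)\bigr).
\]
Up to a constant factor, $\mu$ dominates each semimeasure enumerable in $\alpha$. In particular, every cylinder has positive measure.

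Let $t$ be a uniform test. Then $\eta(\sigma)=\int_{[\sigma]}t(\mu,x)\,d\mu(x)$ is a semimeasure enumerable in $\mu$, hence in $\alpha$. So there is $C$ with $\eta(\sigma)\le C\mu(\sigma)$ for all $\sigma$. If $t(\mu,x)>C$ for some $x$, then by lower semicontinuity $t(\mu,\cdot)>C$ on a cylinder $[\sigma]$. This would give $\eta(\sigma)>C\mu(\sigma)$. Hence $t(\mu,\cdot)\le C$, and $\mu$ is neutral.

(4)$\Rightarrow$(3). Let $\beta$ be a diagonal fixed point, and let $A,B$ be disjoint and r.e.\ in $\beta$. There is a computable $f$ such that $f(j)$ names $0$ from $\beta$ if $j\in A$, and names $1$ if $j\in B$. Take $s_j=\beta_{f(j)}$.

(3)$\Rightarrow$(4). Let $P_e$ be the set of $x\in\Cant$ such that the number $0.x$ lies in the closure of every interval in $W_e^\alpha$. Apply Lemma~\ref{lem-select} and put $s_e=\int0.x\,d\nu_e(x)$. Then $s\le\alpha$, and $s_e=y$ whenever $e$ names $y$ from $\alpha$.

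Choose a computable increasing sequence $(d_n)$ of indices of the empty operator, and a computable $c$ with $\Gamma_{c(i,e)}=\Gamma_e\circ\Gamma_i$. For each $i$, define $\beta^i\in\Cube$ by $\beta^i_{d_n}=\alpha_n$, and $\beta^i_e=s_{c(i,e)}$ for all other $e$. Then $\beta^i\equiv\alpha$, and an index for $N(\beta^i)$ relative to $\alpha$ can be computed from $i$. By the recursion theorem, $W_i^\alpha=N(\beta^i)$ for some $i$. For this $i$ we have $W_e^{\beta^i}=W^\alpha_{c(i,e)}$ for all $e$. No $d_n$ names a number, so $\beta^i$ is a diagonal fixed point.
\end{proof}

\subsection{A non-total degree without neutral measures}

We can now answer the question of Day and Miller.

\begin{thm}\label{thm-DM}
Above every Turing degree there is a non-total continuous degree that contains no weakly neutral measure and no diagonal fixed point.
\end{thm}

\begin{proof}
Let $z\in\Cant$ and $\alpha\in K^z$. By (A), the degree of $\alpha\oplus z$ is non-total. By Theorem~\ref{thm-char}, it remains to show that $\alpha\oplus z$ lacks the separation property.

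Otherwise there is $s\le\alpha\oplus z$ with $s_n=0$ whenever $\alpha_n\in U_0$, and $s_n=1$ whenever $\alpha_n\in U_1$. The set
\[
 A=\{(n,0):s_n>0\}\cup\{(n,1):s_n<1\}
\]
is r.e.\ in $\alpha\oplus z$ and has no empty column. No pair $(n,i)\in A$ satisfies $\alpha_n\in U_i$. This contradicts (B).
\end{proof}

A nonempty $\Pi^0_1(\emptyset')$ subset of $\Cube$ has a member computable in $\emptyset''$. Taking $z$ computable gives the following.

\begin{cor*}
There is a product measure, computable in $\emptyset''$, that has no representation of least Turing degree and is not equivalent to any weakly neutral measure.
\end{cor*}

\subsection{A hereditarily weakly infinite-dimensional compactum}

All spaces in this subsection are separable and metrizable. A space is \emph{countable-dimensional} if it is a countable union of zero-dimensional subspaces. It is \emph{weakly infinite-dimensional} if, for every sequence of pairs of disjoint closed sets, there are partitions between the pairs with empty intersection.

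A space has \emph{property C} if, for every sequence $(\mathcal U_n)$ of open covers, there are families $\mathcal V_n$ of pairwise disjoint open sets such that each member of $\mathcal V_n$ lies in a member of $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ is a cover. Property~C implies weak infinite-dimensionality \cite{AG}.

We use three classical facts, all found in \cite{Eng}. In the first two, $Z$ is a zero-dimensional subspace of a space $M$.
\begin{enumerate}[(D1)]
\item Any two disjoint closed subsets of $M$ have disjoint open neighborhoods whose union contains $Z$.
\item For every open cover $\mathcal U$ of $M$, the set $Z$ is covered by pairwise disjoint open subsets of $M$, each lying in a member of $\mathcal U$.
\item (Lelek \cite{Lel}) Every Polish space has a metrizable compactification with countable-dimensional remainder.
\end{enumerate}

As in \cite{Pol81}, we build a complete space fibered over the Cantor set and then compactify it. To control its subspaces we use the argument showing that continuous degrees are almost total \cite{AIMS}: outside a zero-dimensional set, every point computes any oracle we choose.

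\begin{thm}\label{thm-compactum}
There is a compact metrizable space $X$ that is not countable-dimensional and all of whose subspaces have property~C. In particular, every subspace of $X$ is weakly infinite-dimensional.
\end{thm}

\begin{proof}
Let
\[
 Y=\{(z,\alpha)\in\Cant\times\Cube:\alpha\in K^z\}.
\]

\emph{$Y$ is Polish.} Write $Q_e^z$ for the $e$th $\Pi^0_1(z)$ subset of $\Cube$. Let $e_j(z)$ be the index of $K_j$ produced by Theorem~\ref{thm-basis}. It is computed uniformly from $z'$, so each set $\{z:e_j(z)=e\}$ is $F_\sigma$. The complement of $Y$ is
\[
 \bigcup_{j,e}\{(z,\alpha):e_j(z)=e\text{ and }\alpha\notin Q_e^z\},
\]
which is also $F_\sigma$. Thus $Y$ is $G_\delta$. Let $X$ be a compactification of $Y$ as in (D3).

\emph{$X$ is not countable-dimensional.} Otherwise $Y=\bigcup_jY_j$ with each $Y_j$ zero-dimensional. By (D1), choose disjoint open sets $G^0_{j,n},G^1_{j,n}\subseteq\Cant\times\Cube$ that together cover $Y_j$, with
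\[
 \{\alpha_n\le1/3\}\subseteq G^0_{j,n},\qquad \{\alpha_n\ge2/3\}\subseteq G^1_{j,n}.
\]
Choose $z$ relative to which all these sets are uniformly $\Sigma^0_1$, and take $\alpha\in K^z$. Then $(z,\alpha)\in Y_j$ for some $j$. Let $b_n$ be the unique $i$ with $(z,\alpha)\in G^i_{j,n}$. Then $b$ is a rounding of $\alpha$ and $b\le\alpha\oplus z$. This contradicts (A).

\emph{Every $S\subseteq X$ has property C.} Split a given sequence of open covers of $S$ into two infinite sequences $(\mathcal U_n)$ and $(\mathcal U_n')$. Passing to countable subcovers, write $\mathcal U_n=\{S\cap V_{n,i}:i\in\omega\}$ with $V_{n,i}$ open in $X$. Choose open sets $O_{n,i}\subseteq\Cant\times\Cube$ with $O_{n,i}\cap Y=V_{n,i}\cap Y$. Fix an irrational number $r$ such that the $O_{n,i}$ are uniformly $\Sigma^0_1$ in the binary expansion of $r$. The set
\[
 Z=\{(z,\alpha)\in Y:\alpha_m+r\notin\Rat\text{ for all }m\}
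\]
is zero-dimensional, since it lies in a product of zero-dimensional spaces.

Let $T_{n,i}$ be an open subset of $X$ whose trace on $Y$ is $\{(z,\alpha)\in Y:\alpha_n\in U_i\}$. Since $Y$ is dense in $X$, for fixed $n$ the sets $T_{n,i}$ are pairwise disjoint. Hence
\[
 \mathcal V_n=\{S\cap V_{n,i}\cap T_{n,i}:i\in\omega\}
\]
is a disjoint family of open subsets of $S$, each lying in a member of $\mathcal U_n$.

We claim that the families $\mathcal V_n$ cover $(S\cap Y)\setminus Z$. Let $(z,\alpha)$ belong to this set. Then $\alpha_m+r$ is rational for some $m$, so the binary expansion of $r$ is reducible to $\alpha$. It follows that
\[
 A=\{(n,i):(z,\alpha)\in O_{n,i}\}
\]
is r.e.\ in $\alpha\oplus z$. It has no empty column, because each $\mathcal U_n$ covers $S$. By (B), there is $(n,i)\in A$ with $\alpha_n\in U_i$. So $(z,\alpha)\in V_{n,i}\cap T_{n,i}$, which proves the claim.

The rest of $S$ lies in $Z\cup(X\setminus Y)$, so it is a countable union of zero-dimensional sets. Apply (D2) to the $n$th of these sets and the cover $\mathcal U_n'$. Together with the $\mathcal V_n$, the resulting families cover $S$.
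\end{proof}

\section{Concluding remarks and open questions}\label{sec-concl}

By Theorem~\ref{thm-char}, the known fixed point constructions of neutral measures and of Miller's sequences lead to a single class of degrees. Theorem~\ref{thm-DM} shows that this class does not exhaust the non-total degrees, and Theorem~\ref{thm-compactum} is the topological form of that difference.

\subsection*{Open questions}

Every PA degree computes a neutral measure \cite{DM}. Our construction requires more, because the class $K^z$ is only $\Pi^0_1$ in $z'$.

\medskip\noindent
\textbf{Question.} \emph{Does every PA degree bound a non-total degree that contains no neutral measure?}

\medskip
Say that $\alpha$ \emph{avoids itself} if, for every partial function $\psi$ whose graph is r.e.\ in $\alpha$, some set r.e.\ in $\alpha$ has no empty column and is disjoint from that graph. The argument for Theorem~\ref{thm-DM} shows that the separation property implies self-avoidance. By (B), non-totality does not imply it. The remaining implication resembles a pointwise version of the problem whether weak infinite-dimensionality implies property~C.

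\medskip\noindent
\textbf{Question.} \emph{If $\alpha$ avoids itself, must its degree contain a neutral measure?}

\end{document}
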